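# The CR positive mass theorem and the Jerison–Lee conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the positive mass theorem, with rigidity, for asymptotically flat pseudohermitian manifolds of every dimension $2n+1\ge5$. The manifold need not be spin or spherical. Consequently, every closed strictly pseudoconvex CR manifold of dimension at least five, other than the sphere, has CR Yamabe constant strictly below that of the sphere. The main tool is a sharp upper bound for the CR Yamabe constant in terms of the singularities of a Stein filling, proved with the complex Monge–Ampère equation.

## 1. Introduction

All CR manifolds are smooth, connected, integrable and strictly pseudoconvex, of dimension $2n+1$. For a contact form $\theta$ we write $d\theta=ih_{\alpha\bar\beta}\theta^\alpha\wedge\theta^{\bar\beta}$ and $dV=\theta\wedge(d\theta)^n$. The Webster scalar curvature is $R$ and the torsion is $A_{\alpha\beta}$. Put $b=2+2/n$ and $|\nabla_bv|^2=2v_\alpha v^\alpha$. The form $v^{2/n}\theta$ has scalar curvature $v^{-1-2/n}(-b\Delta_bv+Rv)$. The CR Yamabe constant of a closed $M$ is
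$$Y(M)=\inf_\theta\frac{\int_MR\,dV}{(\int_MdV)^{n/(n+1)}},\qquad Y_n:=Y(S^{2n+1})=2\pi n(n+1).$$

### Previous results

Jerison and Lee [JL] proved that $Y(M)\le Y_n$, and that $Y(M)$ is attained when the inequality is strict. They proved strictness for non-spherical $M$ with $n\ge2$. Their conjecture that equality characterizes the sphere leads, in the remaining cases, to a positive mass problem.

* For $n=1$, Cheng–Malchiodi–Yang [CMY1] and Takeuchi [Tak] settled the embeddable case. The non-embeddable Rossi spheres near the standard sphere have negative mass and no minimizer [CMY2].
* For $n\ge3$, Cheng–Chiu–Yang [CCY] proved positivity of the mass for closed *spherical* manifolds.
* For $n=2$, positivity was known for spherical manifolds that satisfy an integrability condition on the Green function [CCY] or are spin (Cheng–Chiu [CC]).

Thus the conjecture and the existence of minimizers were open in dimension five; see the survey [S]. The general positive mass theorem was open in every dimension above three; see [AHP, §1].

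### New results

Let $\mathbb H^n=\{(z,w)\in\mathbb C^n\times\mathbb C:\operatorname{Im}w=|z|^2\}$. Put $t=\operatorname{Re}w$, $\rho=|w|^{1/2}$, $\delta_\Lambda(z,w)=(\Lambda z,\Lambda^2w)$, and
$$\theta_0=\tfrac12(dt+iz_\alpha d\bar z_\alpha-i\bar z_\alpha dz_\alpha),\qquad Z_\alpha=\partial_{z_\alpha}+i\bar z_\alpha\partial_t .$$
A function is $O(\rho^{-a})$ if, for each $j\ge0$, its $j$-fold derivatives along the $Z_\alpha,Z_{\bar\alpha}$ are bounded by $C_j\rho^{-a-j}$.

We call $(N,\theta)$ *asymptotically flat of order $\tau$* if $N$ is the union of a compact set and an end $\{\rho>\rho_0\}\subset\mathbb H^n$ on which
$$\theta=e^f\theta_0,\qquad T^{1,0}N=\operatorname{span}\{Z_\alpha+E_{\alpha\beta}Z_{\bar\beta}\},\qquad f,\,E_{\alpha\beta}=O(\rho^{-\tau}).$$
As in general relativity, the *mass* is the flux of the linearized scalar curvature:
$$m=\lim_{\Lambda\to\infty}\int_{\rho=\Lambda}W\lrcorner\, dV_0,\qquad W=-2\operatorname{Re}\Big[\big((n+1)Z_\beta f+Z_{\bar\alpha}E_{\alpha\beta}\big)Z_{\bar\beta}\Big].$$
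The limit exists if $\tau>n$ and $R\in L^1$, by (5.1) below.

The ends in [CMY1, CC] are a special case. Once their charts are made contact by Gray's theorem, they have $f=a\rho^{-2n}+O(\rho^{-2n-1})$ and $E=O(\rho^{-2n-1})$. Both $m$ and their p-mass are then positive dimensional multiples of $a$.

**Theorem A.** *Let $n\ge2$. Let $(N,\theta)$ be asymptotically flat of order $\tau>n$, with $R\ge0$ and $R\in L^1$. Then $m\ge0$. If $m=0$, then $(N,\theta)$ is isomorphic to $(\mathbb H^n,\theta_0)$.*

**Theorem B.** *Let $M$ be closed, of dimension $2n+1\ge5$. Then $Y(M)<Y_n$ unless $M$ is CR equivalent to the sphere. In particular, $Y(M)$ is always attained.*

So the phenomena found in [CMY2] occur only on non-embeddable three-manifolds.

A *Stein filling* of $M$ is a connected compact normal complex space $X$ with smooth strictly pseudoconvex boundary $M$ and no compact analytic subsets of positive dimension. Every closed embeddable $M$ has one [HL], and embeddability is automatic for $n\ge2$ [BdM]. The next result is new in dimension three as well. In it, $\widehat{\mathrm{vol}}$ denotes Chi Li's normalized volume [LLX], and klt means Kawamata log terminal.

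**Theorem C.** *Let $n\ge1$, let $X$ be a Stein filling of $M$, and suppose $Y(M)>0$. Then every interior point $x$ at which $K_X$ is $\mathbb Q$-Cartier is klt, and*
$$Y(M)\le2\pi n\,\widehat{\mathrm{vol}}(x,X)^{1/(n+1)}.$$
*If $n=1$, then with no assumption on $K_X$ every singularity of $X$ is a quotient $\mathbb C^2/G$ by a finite group acting freely off the origin, and $Y(M)\le4\pi/\sqrt{|G|}$.*

Equality holds for all spherical space forms $S^{2n+1}/G$. Indeed, lifting contact forms gives $Y\ge Y_n|G|^{-1/(n+1)}$, and $\widehat{\mathrm{vol}}=(n+1)^{n+1}/|G|$.

### Method

We remove small neighbourhoods of finitely many points from $X$ and solve a nearly degenerate Monge–Ampère equation on the rest. The solution $u$ gives a contact form $d^cu|_M$, whose total scalar curvature is controlled by the removed points (§§2–3). Applied at a cusp, this shows that certain connected sums with Heisenberg nilmanifolds have $Y\le0$ (§4). Negative mass would produce such a sum with $Y>0$ (§§5–6).

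The inequality of §2 was suggested by the curvature of Monge–Ampère foliations [BB] and the convexity of the K-energy [BeB]. Passing to a compact quotient is Lohkamp's idea in the Riemannian case [Lo]. The rigidity proof follows the variational scheme of Schoen–Yau [SY], and §7 adapts Schoen's test function argument [Sc]. Related upper bounds for equivariant Yamabe invariants of Sasaki manifolds appear in [LLS].

## 2. An inequality for the total Webster curvature

Let $d^c=\frac i2(\bar\partial-\partial)$, so that $dd^c=i\partial\bar\partial$. We abbreviate plurisubharmonic to psh. Level sets are oriented as boundaries of sublevel sets.

**Proposition 2.1.** *Let $\Omega$ be a compact complex $(n+1)$-manifold with boundary $M\sqcup\Sigma$. Let $u:\Omega\to[-T,0]$ be smooth and strictly psh, with $u=0$ on $M$, $u=-T$ on $\Sigma$, and $du\ne0$ on $\partial\Omega$. Suppose that $\omega=dd^cu$ has $\operatorname{Ric}\omega\le0$. For a constant $\varepsilon>0$ put*
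$$P=|\partial u|^2_\omega-u,\qquad\Psi=\log(\varepsilon P),\qquad\mu=d^cu\wedge\omega^n.$$
*Then $\theta=d^cu|_M$ satisfies*
$$\frac1n\int_MR\,dV\le(n+1)\int_M\frac\mu P+\frac IT,\qquad I:=\int_\Sigma\Psi\mu-\int_M\Psi\mu+\int_\Omega\Psi\,\omega^{n+1}.\tag{2.1}$$

*Proof.* The maximum principle gives $u<0$ off $M$, so $P>0$. Put $\eta=-\operatorname{Ric}\omega\ge0$ and $\sigma=dd^c\Psi+\eta$. We first show that
$$\sigma\wedge\omega^n\ge0.\tag{2.2}$$
Use covariant derivatives in a unitary frame, and let $\Delta=\operatorname{tr}_\omega dd^c$. Since $u_{j\bar k}=\delta_{jk}$, we have $P_k=u_{jk}u_{\bar j}$. Commuting derivatives, and using $|\partial u|^2\le P$, gives
$$\Delta P=\sum|u_{jk}|^2+R_{j\bar k}u_ku_{\bar j}\ge\sum|u_{jk}|^2-P\operatorname{tr}_\omega\eta .$$
By Cauchy–Schwarz, $|\partial P|^2\le P\sum|u_{jk}|^2$. Hence $\Delta\log P\ge-\operatorname{tr}_\omega\eta$, which is (2.2).

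In holomorphic coordinates, Fefferman's determinant is $J(u)=P\det(u_{j\bar k})$, so $\sigma=dd^c\log J(u)$. The formula of Li and Luk [LL] states that, on $\ker\theta$, the Webster Ricci form $iR_{\alpha\bar\beta}\theta^\alpha\wedge\theta^{\bar\beta}$ equals
$$-dd^c\log J(u)+(n+1)\frac{\det(u_{j\bar k})}{J(u)}\,d\theta .$$
Taking the trace gives
$$\tfrac1nR\,dV=-\sigma\wedge\theta\wedge(d\theta)^{n-1}+(n+1)P^{-1}dV.\tag{2.3}$$

The function $u+T$ vanishes on $\Sigma$, and $du\wedge d^c\Psi\wedge\omega^n=d\Psi\wedge\mu$. By Stokes' theorem,
$$\int_\Omega(u+T)\,dd^c\Psi\wedge\omega^n=T\int_Md^c\Psi\wedge\omega^n+I=T\int_Mdd^c\Psi\wedge\theta\wedge(d\theta)^{n-1}+I,$$
$$\int_\Omega(u+T)\,\eta\wedge\omega^n=T\int_M\eta\wedge\theta\wedge(d\theta)^{n-1}-\int_\Omega du\wedge d^cu\wedge\eta\wedge\omega^{n-1}.$$
The last integral is nonnegative. Adding the two identities and using (2.2), we obtain
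$$0\le T\int_M\sigma\wedge\theta\wedge(d\theta)^{n-1}+I.$$
Together with (2.3), this proves (2.1). ∎

## 3. The Yamabe constant and the singularities of the filling

We use the following standard facts. A Stein filling $X$ extends across its boundary, so that $X=\{\varrho\le0\}$ in a normal Stein space, with $\varrho$ smooth and strictly psh and $d\varrho\neq0$ on $M$ ([Gr], [He], [Oh]; see also [Le, §8]). Its singular set is finite.

We also use the solution of the Dirichlet problem by Guan and Li [GL, Theorem 1.1]:

> Let $\Omega$ be a compact complex $(n+1)$-manifold with smooth nonempty boundary, and let $\nu$ be a smooth positive volume form. Suppose $\psi\in C^\infty(\Omega)$ is strictly psh and $(dd^c\psi)^{n+1}\ge\nu$. Then there is a strictly psh $u\in C^\infty(\Omega)$ with $(dd^cu)^{n+1}=\nu$, $u\ge\psi$, and $u=\psi$ on $\partial\Omega$.

Here smoothness holds up to the boundary, and no convexity of $\partial\Omega$ is required.

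Fix an interior point $x\in X$ and an $\mathfrak m_x$-primary ideal $\mathfrak a$. Let $\pi$ be a resolution of the germ $(X,x)$, isomorphic off $x$, on which $\mathfrak a$ generates $\mathcal O(-F)$ for a divisor $F=\sum a_iD_i$ with simple normal crossing support. Put
$$d_i=D_i\cdot(-F)^n\ge0.$$
Then $\sum a_id_i>0$ is the multiplicity of $\mathfrak a$.

Call real numbers $A_i$ *admissible* if, for some $r\ge1$, finitely many holomorphic $r$-canonical forms $s_j$ on a punctured neighbourhood of $x$ satisfy
$$\Big(\sum_j|s_j|^2\Big)^{1/r}\ge c\prod_i|y_i|^{2A_i-2}\,|dy|^2,\qquad c>0.\tag{3.1}$$
This is required near each point of $\pi^{-1}(x)$, in coordinates $y$ in which the components through that point are $D_i=\{y_i=0\}$. If $K_X$ is $\mathbb Q$-Cartier at $x$, the log discrepancies of the $D_i$ are admissible.

**Theorem 3.1.** *For admissible $A_i$,*
$$Y(M)\le2\pi n\,\frac{\sum A_id_i}{(\sum a_id_i)^{n/(n+1)}}.\tag{3.2}$$

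*Proof.* **Step 1: a volume form and a subsolution.** Let $S=\{x\}\cup\operatorname{Sing}X$. At $x$ use the ideal $\mathfrak a$ with weight $\gamma_x=1$. At every other $p\in S$ use the maximal ideal with weight $\gamma_p=\gamma>0$, and resolve it as above. We obtain a resolution $\pi:\tilde X\to X$. From now on, $D_i$ runs over all components of $\pi^{-1}(S)$.

By Cartan's Theorem A, finitely many global sections $s_j$ generate the reflexive sheaf $\mathcal O(rK_X)$ on $X$. Then
$$\nu=\Big(\sum|s_j|^2\Big)^{1/r}$$
is a smooth positive volume form on $X\setminus S$ with $\operatorname{Ric}\nu\le0$. It satisfies (3.1) over $x$. It also satisfies (3.1) over the other points of $S$, for some real $A_i$ independent of $\gamma$. This follows from the Nullstellensatz, since the $s_j$ are meromorphic on $\tilde X$ and have no common zero off $\pi^{-1}(S)$.

Choose generators $f_{p,j}$ of the ideals and cutoff functions $\chi_p$ with small disjoint supports, equal to $1$ near $p$. For large $C$, the function
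$$\psi=C\varrho+\sum_{p\in S}\gamma_p\chi_p\log\sum_j|f_{p,j}|^2$$
is strictly psh on $X\setminus S$. It is negative in the interior and is a defining function near $M$.

Let $\ell_i$ be the logarithm of the squared norm of the canonical section of $\mathcal O(D_i)$, for some smooth metric. On $\tilde X$,
$$\psi=\sum a_i\ell_i+\text{a smooth function},\qquad a_i>0.$$
Thus $\omega_\psi=dd^c\psi$ extends smoothly from $X\setminus S$ to $\tilde X$. We have $\int_{D_i}\omega_\psi^n=(2\pi)^nd_i$, where $d_i=D_i\cdot(-\sum a_jD_j)^n$.

Over $S\setminus\{x\}$, the $a_i$ are proportional to $\gamma$ and the $d_i$ to $\gamma^n$. So it suffices to prove (3.2) with sums over all the $D_i$, and then let $\gamma\to0$. We now fix $\gamma$.

**Step 2: asymptotics of $\psi$.** Put $\Sigma_T=\{\psi=-T\}$ and $\mu_\psi=d^c\psi\wedge\omega_\psi^n$. There are $\kappa,T_0>0$ such that
$$|\partial\psi|^2_{\omega_\psi}\ge e^{-\kappa\psi}\quad\text{on }\{\psi\le-T_0\}.\tag{3.3}$$
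To see this, cover $\pi^{-1}(S)$ by finitely many charts as in (3.1). At a given point choose the divisor coordinate $y_i$ of least modulus. Then $|y_i|\le Ce^{c\psi}$ for some $c>0$. The vector $e=y_i\partial_{y_i}$ satisfies $\partial\psi(e)=a_i+O(|y_i|)$ and $|e|^2_{\omega_\psi}\le C|y_i|^2$. This gives (3.3). In particular, $\Sigma_T$ is smooth for $T\ge T_0$.

In the same charts, $d\psi\wedge\mu_\psi\le C\prod|y_i|^{-2}|dy|^2$. By (3.1), the function $B=(n+1)\,d\psi\wedge\mu_\psi/\nu$ therefore satisfies
$$\log B\le C-\sum A_i\ell_i.\tag{3.4}$$

By Stokes' theorem and the Poincaré–Lelong formula, as $T\to\infty$,
$$\int_{\Sigma_T}d^c\ell_i\wedge\omega_\psi^n\to(2\pi)^{n+1}d_i,\qquad\int_{\Sigma_T}\mu_\psi\to(2\pi)^{n+1}\sum a_id_i.\tag{3.5}$$
Integrate the identity
$$d(\ell_i\mu_\psi)=d\psi\wedge d^c\ell_i\wedge\omega_\psi^n+\ell_i\omega_\psi^{n+1}$$
over $\{-T\le\psi\le-T_0\}$. The last term is integrable on $\tilde X$. So Fubini's theorem and (3.5) give
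$$-\frac1T\int_{\Sigma_T}\ell_i\,\mu_\psi\to(2\pi)^{n+1}d_i.\tag{3.6}$$

**Step 3: the Dirichlet problem.** Let $T>T_0+1$ and $\Omega=\{\psi\ge-T\}$. For every sufficiently small $\varepsilon>0$, the Guan–Li theorem gives a smooth strictly psh $u$ with
$$(dd^cu)^{n+1}=\varepsilon\nu,\qquad\psi\le u\le0,\qquad u=\psi\text{ on }\partial\Omega=M\sqcup\Sigma_T.$$
On $\partial\Omega$ write $du=h\,d\psi$. We claim that
$$1\le h\le1+C/T\ \text{ on }\Sigma_T,\qquad c\le h\le1\ \text{ on }M,\tag{3.7}$$
with $c,C>0$ independent of $T$ and $\varepsilon$.

The two comparisons with $1$ follow from $u\ge\psi$. For the others, choose $\phi$ with $\phi'(s)=\exp(-e^{\kappa s}/\kappa)$. On $\{-T\le\psi\le-T_0\}$ set
$$\bar u=-T+k_T\big(\phi(\psi)-\phi(-T)\big),\qquad k_T=\frac T{\phi(-T_0)-\phi(-T)}.$$
Since $1-\phi'$ is positive and integrable at $-\infty$, we have $1\le k_T\le1+C/T$. By (3.3), the form
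$$dd^c\bar u=k_T\phi'(\psi)\big(\omega_\psi-e^{\kappa\psi}\,i\partial\psi\wedge\bar\partial\psi\big)$$
is nowhere positive definite. So $u-\bar u$ has no interior maximum. Moreover $\bar u=u$ on $\Sigma_T$, and $\bar u=0\ge u$ on $\Sigma_{T_0}$. Hence $u\le\bar u$, and $h\le k_T$ on $\Sigma_T$.

It also follows that $u\le-c_1$ on $\Sigma_{T_0+1}$, where $c_1=\phi(-T_0)-\phi(-T_0-1)>0$. On the fixed region $\{\psi\ge-T_0-1\}$, the function $u$ therefore lies below the $\omega_\psi$-harmonic function equal to $0$ on $M$ and to $-c_1$ on $\Sigma_{T_0+1}$. Hopf's lemma gives $h\ge c$ on $M$. This proves (3.7).

**Step 4: the limit.** Since $\operatorname{Ric}\omega=\operatorname{Ric}\nu\le0$, Proposition 2.1 applies to $u$. The identity $|\partial u|_\omega^2\,\omega^{n+1}=(n+1)\,du\wedge\mu$ shows that, on $\partial\Omega$,
$$\mu=h^{n+1}\mu_\psi,\qquad\varepsilon P=h^{n+2}B-\varepsilon u .$$
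We estimate the terms of (2.1), with constants independent of $T$ and $\varepsilon$.

On $M$, (3.7) gives $\int_M\mu\le C$, $|\Psi|\le C$ and $P^{-1}\le C\varepsilon$.

In the interior, Stokes' theorem gives $\int_\Omega du\wedge\mu\le T\int_M\mu$ and $\int_\Omega\omega^{n+1}\le\int_M\mu$. Since $\Psi\le\varepsilon P$,
$$\int_\Omega\Psi\,\omega^{n+1}\le\varepsilon\int_\Omega\big((n+1)\,du\wedge\mu-u\,\omega^{n+1}\big)\le C\varepsilon T.$$

Now choose $\varepsilon=\varepsilon(T)\to0$ so small that $\varepsilon T\le\min_{\Sigma_T}B$ and $\varepsilon\int_\Omega\nu\to0$. On $\Sigma_T$ we then have $\Psi\le C-\sum A_i\ell_i$, by (3.4) and (3.7). Also $|\ell_i|\le CT$ there, because the $\ell_i$ are bounded above and $\sum a_i\ell_i=-T+O(1)$. Thus (3.5)–(3.7) give
$$\limsup_{T\to\infty}\frac1T\int_{\Sigma_T}\Psi\mu\le(2\pi)^{n+1}\sum A_id_i .$$
By (2.1), the contact forms $\theta=d^cu|_M$ satisfy
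$$\limsup_{T\to\infty}\int_MR\,dV\le n(2\pi)^{n+1}\sum A_id_i.$$
Their volumes are
$$\int_MdV=\int_{\Sigma_T}h^{n+1}\mu_\psi+\varepsilon\int_\Omega\nu\ \longrightarrow\ (2\pi)^{n+1}\sum a_id_i.$$
This proves (3.2). ∎

### Proof of Theorem C

The algebraic results quoted here are not needed for Theorems A and B.

Suppose $K_X$ is $\mathbb Q$-Cartier at $x$. By Artin's algebraization theorem and resolution of singularities, $(X,x)$ is the germ of a normal projective variety that is smooth off $x$. Note that $d_i>0$ only if $D_i$ defines a Rees valuation of $\mathfrak a$, that is, only if it survives on the normalized blow-up of $\mathfrak a$.

If $x$ is not klt, then by [BHJ, §9] there is a nontrivial closed subscheme all of whose Rees valuations have log discrepancy $\le0$. It must be supported at $x$. For its ideal, (3.2) gives $Y(M)\le0$, a contradiction. So $x$ is klt.

By Li–Xu [LX] (see also [LLX, §2]), $\widehat{\mathrm{vol}}(x,X)$ is the infimum of $A(D)^{n+1}\,D\cdot(-D)^n$ over Kollár components $D$, where $A(D)$ is the log discrepancy. Such a $D$ is the unique exceptional divisor of a modification at $x$ on which $-D$ is $\mathbb Q$-Cartier and relatively ample. Let $\mathfrak a$ be the direct image of $\mathcal O(-kD)$, with $k$ large and divisible. Then (3.2) reads
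$$Y(M)\le2\pi n\,A(D)\big(D\cdot(-D)^n\big)^{1/(n+1)}.$$
Taking the infimum proves the first assertion.

Now let $n=1$ and let $x$ be any singular point. On a resolution with simple normal crossings, define rational numbers $A_i$ by $K_{\tilde X}\cdot D_j=\sum_i(A_i-1)D_i\cdot D_j$. Suppose $A_1\le0$.

For rational $\delta>0$, define an exceptional $\mathbb Q$-divisor $F=\sum a_iD_i$ by $-F\cdot D_1=1$ and $-F\cdot D_j=\delta$ for $j\ne1$. Then $-F$ is relatively ample, so a multiple of $F$ comes from an $\mathfrak m_x$-primary ideal. The right side of (3.2) is invariant under scaling $F$.

For rational $\delta'>0$, the divisor $K_{\tilde X}-\sum(A_i-1)D_i-\delta'F$ is relatively ample. A multiple of it is generated by sections near $\pi^{-1}(x)$, so the numbers $A_i+\delta'a_i$ are admissible. Letting $\delta',\delta\to0$ in (3.2) gives $Y(M)\le0$, a contradiction.

Hence all $A_i>0$, and $x$ is a quotient singularity [KM, §4.1]. The first assertion now applies, with $\widehat{\mathrm{vol}}=4/|G|$. ∎

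## 4. Connected sums with Heisenberg nilmanifolds

Let $\mathcal S=\{\operatorname{Im}w\ge|z|^2\}$ be the closed Siegel domain. Let $\Gamma_L$ be the lattice of Heisenberg translations
$$(z,w)\mapsto(z+a,\ w+s+2iz\cdot\bar a+i|a|^2),\qquad a\in L\,\mathbb Z[i]^n,\quad s\in L^2\mathbb Z .$$
It preserves $\theta_0$, the function $|z|^2-\operatorname{Im}w$, and the form $dz_1\wedge\dots\wedge dz_n\wedge dw$.

Suppose that a CR manifold $N$ is the union of a compact set and an end $\{\rho>\rho_0\}$ with the standard CR structure. The Cayley transform compactifies it to a closed CR manifold $\hat N=N\cup\{p\}$. For large $L$, let $M_L$ be obtained from $\Gamma_L\backslash\mathbb H^n$ by replacing the ball $\{\rho\le\rho_0+1\}$ with $N\setminus\{\rho>\rho_0+1\}$.

**Theorem 4.1.** *If $\hat N$ is embeddable, in particular if $n\ge2$, then $Y(M_L)\le0$ for all large $L$.*

*Proof.* Let $X$ be a Stein filling of $\hat N$. Near $p$, the Cayley chart is a CR diffeomorphism into the sphere. By Lewy's extension theorem, it extends holomorphically to the pseudoconvex side, smoothly up to the boundary. Its differential at $p$ is complex linear and injective on a real hyperplane, hence invertible. So it identifies a neighbourhood of $p$ in $X$ with a neighbourhood of a boundary point in the closed ball.

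Thus $X\setminus\{p\}$ is the union of a compact set and an end $\mathcal S\cap\{|w|>r_0\}$.

Let $\Phi\ge0$ be a smooth strictly psh function on $X$ vanishing only at $p$, such as the squared distance to $p$ in a holomorphic embedding. Fix $r_1>r_0$, and scale $\Phi$ so that $\Phi>2$ on $\{|w|=r_1\}$. Choose $r_2>r_1$ with $\Phi<1$ on $\{|w|\ge r_2\}$. Define
$$\Phi'=\max\big(\Phi-1,\ e^{|z|^2-\operatorname{Im}w}\big)\ \text{ on }\{|w|\ge r_1\},\qquad\Phi'=\Phi-1\ \text{ elsewhere}.$$
This function is continuous and strictly psh on $X\setminus\{p\}$. It equals $e^{|z|^2-\operatorname{Im}w}$ for $|w|\ge r_2$.

With fibre coordinate $\zeta=e^{2\pi iw/L^2}$, the quotient $\Gamma_L\backslash\mathcal S$ is the punctured disc bundle $\{0<|\zeta|\le e^{-2\pi|z|^2/L^2}\}$ in a negative line bundle over the torus $\mathbb C^n/L\mathbb Z[i]^n$. Add the zero section $D$ and contract it to a normal point $x$ [Gr].

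For large $L$, the compact set $\mathcal S\cap\{|w|\le r_2+1\}$ embeds in this space. Replace $\mathcal S\cap\{|w|\le r_2\}$ by the corresponding compact part of $X\setminus\{p\}$. This gives a compact normal space $X_L$ with boundary $M_L$.

The function $\Phi'$ induces a continuous function on $X_L$ that vanishes at $x$, is positive near $x$ otherwise, and is strictly psh off $x$. By the maximum principle, $X_L$ has no compact analytic subset of positive dimension. So $X_L$ is a Stein filling of $M_L$.

Near $x$, the form $dz_1\wedge\dots\wedge dz_n\wedge dw$ is a constant multiple of $dz_1\wedge\dots\wedge dz_n\wedge d\zeta/\zeta$. Hence $A=0$ is admissible for $D$. Theorem 3.1, applied with $F=kD$ for large $k$, gives $Y(M_L)\le0$. ∎

## 5. Flattening the end

In §§5–6 we assume that $n\ge2$ and that $(N,\theta)$ is asymptotically flat of order $\tau>n$. Let $\chi_0$ be a cutoff supported in the end and equal to $1$ for large $\rho$. Let $\chi_\Lambda=\chi(\rho/\Lambda)$, where $\chi=1$ on $[0,5/4]$ and $\chi=0$ on $[7/4,\infty)$; it is extended by $1$ to the rest of $N$.

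**Scalar curvature.** On the end,
$$R\,dV=\big(\operatorname{div}W+O(\rho^{-2\tau-2})\big)\,dV_0.\tag{5.1}$$
Indeed, $R$ is a smooth function of the 2-jet of $(f,E)$. By the conformal transformation law, its linear part in $f$ is $-(n+1)\Delta_bf$. The tensor $E$ is symmetric. For $f=0$, the coframe $dz_\alpha-\overline{E_{\alpha\beta}}\,d\bar z_\beta$ is unitary to first order. To the same order, the structure equations give
$$\omega_\alpha{}^\alpha=Z_{\bar\alpha}E_{\alpha\beta}\,dz_\beta-\text{conjugate},\qquad R=-2\operatorname{Re}Z_{\bar\beta}Z_{\bar\alpha}E_{\alpha\beta}.$$
So the linear part of $R$ is $\operatorname{div}W$. Rescaling annuli by $\delta_\Lambda$ bounds the quadratic remainder as in (5.1). The same rescaling shows that the curvature and torsion are $O(\rho^{-\tau-2})$.

**Sobolev inequality.** Put $q=(2n+2)/n$, with dual exponent $q'=(2n+2)/(n+2)$. Let $\mathcal D$ be the space of real $v\in L^2_{\rm loc}(N)$ with $\nabla_bv\in L^2$. Each $v\in\mathcal D$ determines a unique constant $v_\infty$ such that
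$$\|v-v_\infty\|_q\le C\|\nabla_bv\|_2.\tag{5.2}$$
On $\mathbb H^n$ this follows from the scale-invariant Poincaré–Sobolev inequality on balls [FS, Je]. It transfers to $N$ by a cutoff and the Poincaré inequality on a compact connected region. We give $\mathcal D$ the norm $(v_\infty^2+\|\nabla_bv\|_2^2)^{1/2}$.

Cutting off $E$ would destroy integrability. We therefore construct CR embeddings of large annuli and cut those off.

**Lemma 5.1.** *For large $\Lambda$ there is an integrable CR structure $J_\Lambda$ on $N$ with the same contact distribution and the following properties. It is the given structure off $\{\rho>\Lambda\}$, it is standard on $\{\rho\ge2\Lambda\}$, and its tensor $E_\Lambda$ is $O(\rho^{-\tau})$ uniformly in $\Lambda$.*

*Proof.* **Step 1: solving $\bar\partial_b$.** Let $\mathcal V$ be the completion of the compactly supported $(0,1)$-forms in the norm $\|\nabla_b\varphi\|_2$. By Kato's inequality and (5.2), it embeds in $L^q$. Tanaka's Weitzenböck formula [Tan] gives
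$$Q(\varphi):=\|\bar\partial_b\varphi\|_2^2+\|\bar\partial_b^*\varphi\|_2^2=\tfrac{n-1}n\|\nabla^{0,1}\varphi\|_2^2+\tfrac1n\|\nabla^{1,0}\varphi\|_2^2+\int\langle\mathcal R\varphi,\varphi\rangle\,dV,$$
where $\mathcal R$ is linear in the Webster curvature. Since $\mathcal R\in L^{n+1}$, the last term is a compact form on $\mathcal V$. Since $n\ge2$, the form $Q$ is Fredholm. Its kernel consists of the forms with $\bar\partial_b\varphi=0$ and $\bar\partial_b^*\varphi=0$.

Let $g\in C^\infty\cap L^2$ satisfy $\bar\partial_bg\in L^{q'}$. By density, $(\bar\partial_bg,\varphi)=(g,\bar\partial_b^*\varphi)$ for all $\varphi\in\mathcal V$. So $\bar\partial_bg$ annihilates the kernel of $Q$. Hence there is $\varphi\in\mathcal V$ with
$$\Box_b\varphi=\bar\partial_bg,\qquad\|\varphi\|_q\le C\|\bar\partial_bg\|_{q'}.\tag{5.3}$$
For $n\ge2$, the operator $\Box_b$ is subelliptic on $(0,1)$-forms [FS], so $\varphi$ is smooth.

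The form $\varphi'=\bar\partial_b^*\bar\partial_b\varphi=\bar\partial_b(g-\bar\partial_b^*\varphi)$ is $\bar\partial_b$-closed. Therefore
$$\|\chi_r\varphi'\|_2^2=\big(\bar\partial_b\varphi,\ 2\chi_r\,\bar\partial_b\chi_r\wedge\varphi'\big)\le Cr^{-1}\|\bar\partial_b\varphi\|_2\,\|\chi_r\varphi'\|_2 .$$
Letting $r\to\infty$ gives $\varphi'=0$. So $g-\bar\partial_b^*\varphi$ is a CR function.

**Step 2: embedding annuli.** Fix an integer $k$ with $2k-2>\tau+n+1$. On $\mathbb H^n$ consider the CR functions
$$G_0=w^k(w+i)^{-2k},\qquad G_\alpha=z_\alpha G_0,\qquad G_{n+1}=wG_0 .$$
Let $G$ be one of them, and put $g=\chi_0\cdot(G\circ\delta_{1/\Lambda})\in L^2(N)$. Then $\bar\partial_bg$ is supported in the end, and
$$|\bar\partial_bg|\le C\rho^{-\tau-1}\min(\rho/\Lambda,\Lambda/\rho)^{2k-2}.$$
Thus $\|\bar\partial_bg\|_{q'}\le C\Lambda^{n+1-\tau}$. Let $\varphi$ solve (5.3).

Pull back by $\delta_\Lambda$ to $\mathcal A=\{1/4<\rho<4\}$, with contact form $\Lambda^{-2}\delta_\Lambda^*\theta$. The rescaled structures converge smoothly to the standard one. For the rescaled operators, $\tilde\varphi=\Lambda^{-2}\delta_\Lambda^*\varphi$ satisfies
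$$\Box_b\tilde\varphi=\bar\partial_bG,\qquad\|\tilde\varphi\|_{L^q(\mathcal A)}\le\Lambda^{-n-1}\|\varphi\|_q\le C\Lambda^{-\tau}.$$
Moreover $\bar\partial_bG=O(\Lambda^{-\tau})$ in every $C^j(\mathcal A)$. The interior subelliptic estimates are uniform in $\Lambda$. They give $\tilde\varphi=O(\Lambda^{-\tau})$ in every $C^j$ on $\mathcal A'=\{1/2\le\rho\le3\}$.

We obtain functions $\tilde G_j=G_j+O(\Lambda^{-\tau})$ on $\mathcal A'$ that are CR for the rescaled structure. Since $G_0$ has no zeros on $\mathcal A'$, the map
$$\iota_\Lambda=(\tilde G_1/\tilde G_0,\dots,\tilde G_{n+1}/\tilde G_0)$$
is a CR immersion. It differs from the inclusion $\iota=(z,w)$ by $O(\Lambda^{-\tau})$ in every $C^j$.

**Step 3: interpolation.** The immersion $\chi(\rho)\iota_\Lambda+(1-\chi(\rho))\iota$ induces an integrable CR structure on $\mathcal A'$. This is the rescaled structure for $\rho\le5/4$ and the standard structure for $\rho\ge7/4$. It is $O(\Lambda^{-\tau})$-close to the standard structure everywhere.

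Gray's theorem gives a diffeomorphism that restores the standard contact distribution. It is supported in $\{5/4\le\rho\le7/4\}$ and is $O(\Lambda^{-\tau})$-close to the identity in every $C^j$. Apply it and scale back. ∎

## 6. Proof of Theorem A

If $R\in L^1$, then $R\in L^1\cap L^{q'}\cap L^{n+1}$. So, by (5.2), the quadratic form
$$\mathcal E(v)=\int_N\big(b|\nabla_bv|^2+Rv^2\big)\,dV$$
is bounded on $\mathcal D$. Call a form *coercive* if it is bounded below by a positive multiple of the squared norm of $\mathcal D$. The next statement needs no sign condition on $R$.

**Proposition 6.1.** *If $R\in L^1$, then $\mathcal H(v)=\mathcal E(v)-m\,v_\infty^2$ is not coercive.*

*Proof.* Equip $N$ with $J_\Lambda$ and with the contact form $\theta_\Lambda$ that equals $e^{\chi_\Lambda f}\theta_0$ on the end and $\theta$ elsewhere. Let $R_\Lambda$ and $\mathcal E_\Lambda$ be the corresponding curvature and quadratic form.

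On the annulus $\{\Lambda\le\rho\le2\Lambda\}$, we have
$$\int R_\Lambda\,dV_\Lambda=-m+o(1),\qquad\|R_\Lambda\|_{q'}\le C\Lambda^{n-\tau},\qquad\|R_\Lambda\|_{n+1}\le C\Lambda^{-\tau}.$$
The first statement follows from (5.1) and the divergence theorem, since the quadratic error integrates to $O(\Lambda^{2n-2\tau})$. The others follow from $|R_\Lambda|\le C\Lambda^{-\tau-2}$.

Also $R_\Lambda=0$ for $\rho\ge2\Lambda$, and the $L^1$, $L^{q'}$ and $L^{n+1}$ norms of $R$ on $\{\rho\ge\Lambda\}$ tend to zero. Write $v=v_\infty+(v-v_\infty)$ and use (5.2). It follows that $\mathcal E_\Lambda\to\mathcal H$ in the norm of quadratic forms on $\mathcal D$.

Suppose that $\mathcal H$ is coercive. Then $\mathcal E_\Lambda$ is coercive for some $\Lambda$, which we fix. Form the closed manifolds $M_L$ of §4 from $(N,J_\Lambda)$. The form $\theta_\Lambda$ induces a contact form on $M_L$ whose curvature is supported in the fixed compact set $K=N\setminus\{\rho>2\Lambda\}$.

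By Theorem 4.1, $Y(M_L)\le0$. So the first eigenvalue of $-b\Delta_b+R_\Lambda$ on $M_L$ is nonpositive. Normalize a positive first eigenfunction $v_L$ by $\int_Kv_L^2\,dV_\Lambda=1$. Then
$$b\int_{M_L}|\nabla_bv_L|^2dV_\Lambda\le-\int_KR_\Lambda v_L^2\,dV_\Lambda\le C .$$

Every compact subset of $N$ lies in $M_L$ for large $L$. By the local Poincaré inequality and Rellich's theorem, a subsequence of $v_L$ converges in $L^2_{\rm loc}(N)$, with locally weakly convergent gradients. The limit $v$ belongs to $\mathcal D$, is nonzero, and has $\mathcal E_\Lambda(v)\le0$. This contradicts coercivity. ∎

**Positivity.** Suppose $R\ge0$ and $m\le0$. Then
$$\mathcal H(v)\ge b\|\nabla_bv\|_2^2\qquad\text{and}\qquad\mathcal H(v)\ge\Big(|m|+\tfrac12\int R\,dV\Big)v_\infty^2-C\|\nabla_bv\|_2^2 .$$
So $\mathcal H$ is coercive unless $m=0$ and $R\equiv0$. By Proposition 6.1, $m\ge0$, and $m=0$ forces $R\equiv0$.

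From now on suppose $m=0$ and $R\equiv0$.

**Rigidity, step 1: stationarity.** Let $J_s$ be a smooth family of integrable CR structures on $\ker\theta$. Assume that it equals the given structure for $s=0$ and outside a fixed compact set. The mass of $(J_s,\theta)$ is zero. Its curvature $R_s$ is compactly supported and of size $O(s)$. By (5.2), for small $s$,
$$\mathcal H_s(v)\ge\tfrac b4\|\nabla_bv\|_2^2+\Big(\int R_s\,dV-Cs^2\Big)v_\infty^2 .$$
Proposition 6.1, applied for both signs of $s$, gives $\frac d{ds}\big|_0\int R_s\,dV=0$.

Let $e_\alpha$ be a local unitary frame of $T^{1,0}N$. Write $T^{0,1}_s$ as the span of $e_{\bar\alpha}+sH_{\bar\alpha\bar\beta}e_\beta+O(s^2)$. The first variation formula for the total Webster curvature [CC, §3.1] then gives
$$\operatorname{Im}\int_NA_{\alpha\beta}H_{\bar\alpha\bar\beta}\,dV=0.\tag{6.1}$$

**Step 2: the torsion vanishes.** Let $\xi$ be the Reeb field and let $g\in C_c^\infty(N,\mathbb C)$. For large $\Lambda$, the structure $J_\Lambda$ is the given one near $\operatorname{supp}g$. The compactification of $(N,J_\Lambda)$ is a real hypersurface in a complex manifold, by the facts recalled in §3. Along it, the holomorphic tangent bundle is $\mathbb CTN/T^{0,1}N$.

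Move the hypersurface by the flow of a real vector field, supported near $\operatorname{supp}g$, whose $(1,0)$-part along $N$ is the class of $V=g\xi+ig_{\bar\beta}e_\beta$. The structure equations give
$$[e_{\bar\alpha},V]\equiv(A_{\bar\alpha\bar\beta}\,g+ig_{\bar\beta\bar\alpha})\,e_\beta\pmod{T^{0,1}N}.$$
There is no $\xi$-component, so the contact distribution changes only to second order. After a Gray correction of size $O(s^2)$, we obtain a family as in Step 1 with
$$H_{\bar\alpha\bar\beta}=-(A_{\bar\alpha\bar\beta}\,g+ig_{\bar\beta\bar\alpha}).$$
Applying (6.1) to $g$ and to $ig$ yields
$$\int_N|A|^2g\,dV=-i\int_NA_{\alpha\beta}\,g_{\bar\beta\bar\alpha}\,dV.\tag{6.2}$$

By a cutoff argument, (6.2) also holds for
$$g_L=1-\chi_0+\chi_0\,(1-iw/L^2)^{-n},$$
since $g_L=O(\rho^{-2n})$ for fixed $L$. As $L\to\infty$, we have $g_L\to1$ smoothly on compact sets, and $g_L=O(1)$ uniformly in $L$.

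Far out, $g_L$ is CR for the standard structure. Hence $(g_L)_{\bar\beta\bar\alpha}=O(\rho^{-\tau-2})$ uniformly in $L$. Both integrands in (6.2) are therefore bounded on the end by $C\rho^{-2\tau-4}$, which is integrable. Dominated convergence gives $\int|A|^2dV=0$.

**Step 3: the curvature vanishes.** The Webster metric, $\theta^2$ plus the Levi metric, is complete, because on the end it is uniformly equivalent to a left-invariant metric. Since $A=0$, the Reeb field is Killing, hence complete, and its flow preserves the pseudohermitian structure.

On the end, $\xi t=2+O(\rho^{-\tau})$. So an orbit starting where $t$ is large tends to infinity. The flow is isometric, so every orbit tends to infinity. The norm of the Webster curvature tensor is constant along orbits and tends to zero at infinity. Hence the curvature vanishes.

The structure equations are now the Maurer–Cartan equations of $\mathbb H^n$. By completeness, the universal cover of $(N,\theta)$ is $(\mathbb H^n,\theta_0)$.

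A closed end $\{\rho\ge\Lambda\}$ of $N$ is simply connected. Its preimage in $\mathbb H^n\cong\mathbb R^{2n+1}$ consists of $|\pi_1N|$ disjoint copies. Each copy is closed and noncompact with compact boundary, so it contains the exterior of a ball. There can be only one such copy. Hence $N\cong\mathbb H^n$. ∎

## 7. Proof of Theorem B

We may assume $Y(M)>0$. By [JL], we may also assume that $M$ is spherical. Fix $p\in M$. A spherical chart that sends $p$ to infinity gives $N=M\setminus\{p\}$ a standard end. Choose a contact form $\theta_1$ on $N$ equal to $\theta_0$ far out.

In a flat chart centred at $p$, the Green function of the conformal sub-Laplacian is a multiple of $\rho^{-2n}$ plus a smooth function, by hypoellipticity. After inversion and normalization, it becomes a positive function $G$ on $N$ with
$$(-b\Delta_b+R)\,G=0\ \text{ with respect to }\theta_1,\qquad G=1+O(\rho^{-2n}).$$
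So $G^{2/n}\theta_1$ is scalar-flat and asymptotically flat of order $2n$, with $W=-b\nabla_bG/G$. Let $m$ be its mass. Integration by parts gives $\mathcal E_{\theta_1}(G)=-m$.

If $m=0$, then $N\cong\mathbb H^n$ by Theorem A. So $M$ is closed, spherical and simply connected. Its developing map is then a CR diffeomorphism onto the sphere.

Otherwise $m>0$, by Theorem A. For large $\Lambda$, the positive function $v=\chi_\Lambda G+1-\chi_\Lambda$ has $\mathcal E_{\theta_1}(v)=-c<0$. Thus $\theta_2=v^{2/n}\theta_1$ equals $\theta_0$ far out and has total scalar curvature $-c$.

Let $U_L=|1-iw/L^2|^{-n}$. The form $U_L^{2/n}\theta_0$ is a standard contact form of the sphere in a Cayley chart. Its volume is $\mathsf V_L=c_nL^{2n+2}$, and
$$b\int_{\mathbb H^n}|\nabla_bU_L|^2dV_0=Y_n\mathsf V_L^{n/(n+1)}.$$
The form $(1-\chi_0+\chi_0U_L)^{2/n}\theta_2$ extends to a smooth contact form on $M$. Since $U_L\to1$ smoothly on compact sets, it satisfies
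$$\int_MR\,dV=Y_n\mathsf V_L^{n/(n+1)}-c+o(1),\qquad\int_MdV=\mathsf V_L+O(1).$$
The second equation gives $(\int_MdV)^{n/(n+1)}=\mathsf V_L^{n/(n+1)}+O(L^{-2})$. Hence the Yamabe quotient is less than $Y_n$ for large $L$. A minimizer exists by [JL]. ∎
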